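# Exponentially many stable communities in strongly heterogeneous ecosystems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the stable, uninvadable equilibria of the random Lotka-Volterra model at large heterogeneity $\sigma$, for a typical sample and without replicas. They are exponentially numerous for every positive correlation $\gamma$ between reciprocal interactions, which disproves a recently predicted threshold $\gamma\approx0.549$. We obtain their complexity as a function of diversity up to May's bound. For symmetric interactions the total complexity is asymptotic to $\log\sigma/(4\sigma^2)$. With weak demographic noise and immigration, exponentially many states have exponentially long lifetimes.

## 1. Introduction

A single pool of species can assemble into different communities. Such alternative states are invoked to explain why similar hosts carry different microbiota, and why a disturbed ecosystem may fail to recover. For a diverse pool, one would like to know: i) how many communities resist both small perturbations and invasions; ii) how many species they contain; iii) whether they survive when interactions are not symmetric; iv) how long they last in a finite population.

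The review [1] describes the picture offered by spin-glass theory. For symmetric interactions and weak noise, the replica method predicts exponentially many locally stable equilibria. For non-symmetric interactions, chaotic dynamics is expected to take the place of this phase. Here we answer the four questions by proof, in the regime of strong heterogeneity.

### 1.1. How many is many?

Let the interactions among $S$ species have mean $\mu/S$, variance $\sigma^2/S$ and reciprocal correlation $\gamma$. May's argument [2] suggests that the fraction of species in a stable community is at most
$$\phi_M=\frac1{(1+\gamma)^2\sigma^2}.$$
The cavity solution reaches this bound at $\sigma=\sqrt2/(1+\gamma)$ [3]. Beyond that point, the symmetric model was analysed with replicas in [4,5]. Kac-Rice computations of the complexity, *i.e.* the exponential growth rate of the number of equilibria, were performed in [6,7]. They find no stable uninvadable equilibrium at $\gamma=0$, and [7] asks whether the quenched complexity of stable equilibria can be positive at larger $\gamma$.

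The most complete answer so far is due to Louis-Sarrola and Ros [8], who solve the replica-symmetric Kac-Rice equations numerically. They find a *robust* phase, with exponentially many stable uninvadable equilibria, above a line $\gamma_{FR}(\sigma)$. From the fit $\gamma_{FR}\approx0.549+0.318/\sigma$ they conclude that this phase is absent for $\gamma\le0.549$. We show that this extrapolation fails: the robust phase contains the region $\gamma\ge(1+o(1))/\sqrt{\log\sigma}$. Such a slow decay is easily mistaken for a plateau.

On the rigorous side, Gueddari and Hachem [9] proved a Parisi formula for the symmetric model, which does not count equilibria. Exponentially many stable communities have been constructed for specially designed matrices [10]. To our knowledge, their existence in a typical sample of the random model had not been proved, even at $\gamma=1$.

Our method combines a second-moment bound with concentration of measure, an idea due to Frieze [11]. The candidate communities are related to the large-average submatrices studied in [12,13]. The main additional step turns these candidates into exact equilibria and proves their stability up to May's bound, although the Jacobian is not symmetric.

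## 2. The Lotka-Volterra model at strong heterogeneity

The abundances obey the Itô equations
$$dN_i=\Big[N_i\Big(1-N_i-\sum_{j\ne i}\alpha_{ij}N_j\Big)+\lambda\Big]dt+\sqrt{2TN_i}\,dB_i,\qquad \alpha_{ij}=\frac\mu S+\sigma W_{ij}. \tag{1}$$
The matrix $W$ is centred Gaussian, with $S\,\mathbb E W_{ij}W_{kl}=\delta_{ik}\delta_{jl}+\gamma\delta_{il}\delta_{jk}$ and $0<\gamma\le1$. "With high probability" (w.h.p.) refers to $S\to\infty$ at fixed parameters. The growth rates are $\mathbf 1-MN$, where
$$M=I+\sigma W+\frac\mu S\mathbf 1\mathbf 1^{\mathsf T}+E .$$
The diagonal matrix $E$ restores $M_{ii}=1$, and $\|E\|\le S^{-1/3}$ w.h.p. The proofs apply unchanged to the convention $E=0$ of [8].

For $T=\lambda=0$, an *uninvadable equilibrium* is a vector $x\ge0$ with $Mx\ge\mathbf 1$ and equality on its support $U$. Almost surely every $M_{UU}$ is invertible, so each support carries at most one equilibrium. Almost surely the inequalities off $U$ are also strict, since the rows $M_{iU}$, $i\notin U$, are independent of $M_{UU}$.

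We call $x$ *stable* if both $\mathrm{diag}(x_U)M_{UU}$ and $M_{UU}$ have all their eigenvalues in the open right half-plane. The first condition gives local asymptotic stability, and the second is the criterion used in [8]. They are equivalent when $\gamma=1$.

Let $\mathcal N(\phi)$ count the uninvadable equilibria with at most $\phi S$ species, and $\mathcal N_{\rm st}(\phi)$ the stable ones among them. Set
$$L=\log\frac1\phi,\qquad \tau=\sqrt{2L},\qquad r=\frac1y=\sigma\sqrt\phi,$$
$$b=L-\frac{(\tau+y)^2}{2(1+\gamma)}=\frac{\gamma L-\tau y-y^2/2}{1+\gamma}. \tag{2}$$

**Theorem 1.** For each $\varepsilon\in(0,1)$ there is a constant $C_0$ such that the following holds.

(a) There is $\sigma_0(\varepsilon)$, independent of $\gamma$, with this property. If $\sigma\ge\sigma_0$, $\mu\ge3\sigma^2\log\sigma$, $(1+\gamma)r\le1-\varepsilon$ and $b\ge C_0\log L$, then w.h.p.
$$\mathcal N_{\rm st}(\phi)\ge\exp\{S\phi\,(b-C_0\log L)\}.$$

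(b) If $\sigma\ge\sigma_1(\gamma)$ and $\phi\le2/\sigma^2$, then for every real $\mu$, w.h.p.
$$\mathcal N(\phi)\le\exp\{S\phi\,(b+C_0\log L)\}.$$
In particular, there is no such equilibrium when the exponent is negative.

**Corollary 2.** Let $\mu\ge3\sigma^2\log\sigma$. The following statements hold w.h.p., with $o(1)\to0$ as $\sigma\to\infty$.

i) If $\sigma\ge\sigma_2(\varepsilon)$ and $\gamma\ge(1+\varepsilon)/\sqrt{\log\sigma}$, there are exponentially many stable uninvadable equilibria.

ii) For fixed $\gamma$,
$$\frac1S\log\mathcal N_{\rm st}(\phi_M)=(1+o(1))\frac{2\gamma}{(1+\gamma)^3}\,\frac{\log\sigma}{\sigma^2}.$$

iii) For $\gamma=1$, the total number of stable uninvadable equilibria is $\exp\{(1+o(1))S\log\sigma/(4\sigma^2)\}$.

iv) For fixed $\gamma$, the least fraction of species in an uninvadable equilibrium, and likewise in a stable one, is
$$\frac{1+o(1)}{4(\sqrt{1+\gamma}-1)^2\sigma^2\log\sigma}.$$

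**Theorem 3.** Assume the hypotheses of Theorem 1(a), and also $r\sqrt{2(1+\gamma)}\le1-\varepsilon$, which is no further restriction at $\gamma=1$. Fix $q>0$ and let $\sigma\ge\sigma_3(\varepsilon,q)$, $\sigma^{-q}\le\mu^2\lambda\le1$ and $0\le T\le\lambda/3$.

Then w.h.p. there are at least $\exp\{S\phi(b-C_0\log L)\}$ pairwise disjoint open subsets $\Omega_j$ of the orthant, with nonempty open subsets $\Omega'_j\subset\Omega_j$, having the following property. Started anywhere in $\Omega_j'$, the process (1) leaves $\Omega_j$ before time $e^{cS}$ with probability at most $e^{-cS}$. Here $c>0$ does not depend on $S$.

At large $\sigma$, the condition on $\mu$ covers the whole region where the symmetric energy $\frac12N^{\mathsf T}MN-\mathbf 1\cdot N$ is bounded below. To see this, let $e_1$ be the normalized indicator of a fixed set of $\lfloor\sigma^{-6}S\rfloor$ species. Let $e_2$ be that of the $\lfloor\sigma^{-2}S\rfloor$ other species with the smallest $(We_1)_i$. With $a=2\sqrt{\log\sigma}$, the law of large numbers gives $\sigma e_2^{\mathsf T}We_1=-(1+o(1))a$, while $e_1^{\mathsf T}We_1$ and $e_2^{\mathsf T}We_2$ tend to zero. Thus $x=ae_1+e_2\ge0$ satisfies
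$$x^{\mathsf T}Mx=-(1+o(1))a^2+(1+o(1))\mu/\sigma^2,$$
which is negative when $\mu\le3\sigma^2\log\sigma$.

In the proofs, $\sigma$ is large, and $C,c>0$ denote constants depending at most on $\varepsilon$ (and on $q$ in Section 5). We repeatedly use the following bound: w.h.p., simultaneously for all $1\le n\le S$,
$$\|W_{II'}\|\le C\sqrt{\frac nS\log\frac{eS}n}\qquad\text{whenever }|I|,|I'|\le n. \tag{3}$$
Indeed, $u^{\mathsf T}Wv$ has variance at most $2/S$ for unit vectors. One takes a union bound over $\binom Sn^2$ pairs of sets and two $1/4$-nets of size $9^n$.

## 3. The entropic cost of resisting invasions

We first prove Theorem 1(b). Consider an uninvadable equilibrium $x$ with support $A$ of size $1\le k\le2S/\sigma^2$. Evaluate $L,\tau,y,b$ at $k/S$. Put $u=x/\|x\|$ and $h=-\sqrt S\,Wu$. The equilibrium conditions say that, for some number $\theta$,
$$h_i=\theta+y\sqrt k\,(1+E_{ii})u_i\quad(i\in A),\qquad h_i\le\theta\quad(i\notin A). \tag{4}$$
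For each $A$, fix an $L^{-2}$-net of the nonnegative unit vectors supported on $A$, of size at most $(3L^2)^k$. Let $u'$ be a net point nearest to $u$, and $h'=-\sqrt SWu'$. By Eq. (3),
$$\|(h-h')_I\|\le C\sqrt k\,L^{-3/2}\qquad\text{for }|I|\le k. \tag{5}$$

*The threshold $\theta$ is large.* For fixed $(A,u')$, the variables $h'_i$, $i\notin A$, are independent standard Gaussians. The number of them above $\sqrt{2L-4\log L}$ is binomial with mean at least $50kL$. It is therefore smaller than $k$ with probability at most $e^{-6kL}$.

There are at most $e^{2kL}$ pairs $(A,u')$, and $\sum_ke^{-4k\log(S/k)}\to0$. So w.h.p. this number is at least $k$ for all pairs and all $k$. Eqs. (4) and (5) then give
$$\theta\ge\sqrt{2L-5\log L}.$$

*The field on the support is unlikely.* For fixed $(A,u')$, the vector $h'_A$ has covariance $I+\gamma u'u'^{\mathsf T}$. Hence
$$Q(h'_A)\sim\chi^2_k,\qquad\text{where }Q(v)=\|v\|^2-\frac\gamma{1+\gamma}(u'\cdot v)^2 .$$
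By Eqs. (4) and (5), $h'_A$ equals $\theta\mathbf 1+y\sqrt k\,u'$ up to a relative error $CL^{-2}$ in norm. With $\bar u=\mathbf 1\cdot u'/\sqrt k\in[0,1]$, concavity in $\bar u$ gives
$$\frac{Q(\theta\mathbf 1+y\sqrt ku')}k=\theta^2+2\theta y\bar u+y^2-\frac{\gamma(\theta\bar u+y)^2}{1+\gamma}\ \ge\ \min\Big\{\frac{(\theta+y)^2}{1+\gamma},\ \theta^2+\frac{y^2}{1+\gamma}\Big\}.$$
The right side increases with $\theta$ and $y$. Setting $\bar y=\min(y,\tau)$, we obtain
$$\frac{Q(h_A')}k\ge\min\Big\{\frac{(\tau+\bar y)^2}{1+\gamma},\ \tau^2+\frac{\bar y^2}{1+\gamma}\Big\}-C\log L. \tag{6}$$

Now use $\mathbb P(\chi_k^2\ge ks)\le e^{-k(s-1-\log s)/2}$ for $s\ge1$. The expected number of pairs $(A,u')$ satisfying Eq. (6) is at most
$$\exp\Big\{k\Big(\max\Big\{L-\frac{(\tau+\bar y)^2}{2(1+\gamma)},\ -\frac{\bar y^2}{2(1+\gamma)}\Big\}+C\log L\Big)\Big\}.$$
If $y\ge\tau$, this is at most $e^{-kL/4}$, and the sum over these $k$ tends to zero.

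If $y<\tau$, then $k>S/\sigma^3$, and the first entry of the maximum is $b$. The second entry is the larger one only when $y>\gamma\tau/2$, and it is then below $-\gamma^2L/8$. For $\sigma\ge\sigma_1(\gamma)$, such terms are exponentially small in $S$.

Finally, $b+C\log L$ increases with $k/S$ on $(0,2/\sigma^2]$. Indeed, since $L=2\log(\sigma y)$, its derivative in $y$ is
$$\frac2y+\frac{2C}{yL}-\frac{\tau+y}{1+\gamma}\Big(1+\frac2{\tau y}\Big)<0 .$$
Summing over $k\le\phi S$ and applying Markov's inequality proves (b). ∎

## 4. Flat communities up to the edge of stability

We now prove Theorem 1(a). Take $k=\lfloor(1-1/L)\phi S\rfloor$, and from now on write $\phi$ for $k/S$. This changes $b$ by $O(1)$ and $\phi b$ by $O(\phi)$, which is absorbed in $C_0$. Define
$$\delta=L^{-7},\qquad m=\lfloor kL^{-8}\rfloor,\qquad \tau_+=\sqrt{2L+30\log L},$$
$$t=\tau_++y+L^{-1/2},\qquad J=\frac{t^2}{2(1+\gamma)},\qquad \kappa=\mu\phi-rt .$$
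Since $b>0$, we have $\tau+y<\sqrt2\,\tau$. Hence $r\tau>2.4$ and $L=(2+o(1))\log\sigma$. Moreover,
$$L-J=b+O(\log L)\ge\tfrac12C_0\log L,$$
so $t\le\sqrt2\tau$. Finally, $\mu\phi\ge0.74(r\tau)^2$ and $rt\le0.59(r\tau)^2$, which give
$$rt\le\tfrac45\mu\phi,\qquad \kappa\ge\tfrac15\mu\phi\ge\tfrac14r^2L. \tag{7}$$

### 4.1. Flat and regular sets

For $|A|=k$, put $e=\mathbf 1_A/\sqrt k$ and $h=-\sqrt SWe$. We call $A$ *flat* if $\|h_A-t\mathbf 1\|\le\delta\sqrt k$.

For a set $B$ with $|B|\le m$, put $V=A\cup B$ and $f=\mathbf 1_V/\sqrt k$. Let $P$ be the orthogonal projection on the span of $f$ and the coordinate vectors in $B$. We call $A$ *regular* if
$$\sum_{i\notin A}(h_i-\tau_+)_+^2\le\delta^2k$$
and, for every such $B$,
$$\sigma W_{VV}=Y-rt\,ff^{\mathsf T}+af^{\mathsf T}+fa'^{\mathsf T}+\Xi,\qquad\|a\|,\|a'\|\le Cr,\quad\|\Xi\|\le1/L, \tag{8}$$
with a real matrix $Y$ satisfying the two conditions below.

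- **(Y1)** $\|Y\|\le3r$, $\|Y_{BB}\|\le1/L$, and $\frac12(Y+Y^{\mathsf T})\succeq-r\sqrt{2(1+\gamma)}-\varepsilon/2$.
- **(Y2)** If $r\ge r_0$, $\operatorname{Re}z\ge0$ and $|z|\le z_0$, then $G=(1+z+Y)^{-1}$ has norm at most $C$. Moreover, $\|PGP-gP\|\le\eta$ for some number $g$ with $|1/g-1-z|\le\frac12$.

The constants $r_0$, $z_0$ and $\eta$ are fixed, in this order, in the proof of Lemma 6. The constants $C$ here do not depend on $\eta$.

We use two results of O'Rourke and Renfrew [14, Theorem 2.10 and Section 5]. Let $Z$ be an $n\times n$ matrix distributed as $W$ with $S=n$. Let $\mathcal E$ be the filled ellipse with semi-axes $1+\gamma$ and $1-\gamma$, which is a segment if $\gamma=1$.

- For $d>0$ there is $c_0>0$ such that, almost surely for large $n$, the least singular value of $Z-\zeta$ is at least $c_0$ whenever $\operatorname{dist}(\zeta,\mathcal E)\ge d$.
- For $\zeta\notin\mathcal E$ and deterministic unit vectors $u,v$, we have $u^{\mathsf T}(Z-\zeta)^{-1}v-\mathfrak m(\zeta)\,u\cdot v\to0$ almost surely. Here $1/\mathfrak m=-\zeta-\gamma\mathfrak m$ and $|\mathfrak m|<1$.

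The constant $c_0$ can be chosen uniformly in $\gamma\in[0,1]$. This follows by compactness from the coupling $Z=\sqrt{(1+\gamma)/2}\,Z_{\rm sym}+\sqrt{(1-\gamma)/2}\,Z_{\rm anti}$, which is continuous in operator norm.

**Lemma 4.** Conditionally on being flat, $A$ is regular with probability $1-o(1)$ as $S\to\infty$.

*Proof.* Let $X$ be an independent copy of $W$. By Gaussian regression, conditionally on $W_{AA}e$ the matrix $W$ has the law of
$$X+\upsilon e^{\mathsf T}+\gamma e\upsilon^{\mathsf T}-\gamma(e\cdot\upsilon)ee^{\mathsf T},\qquad \upsilon=W_{AA}e-X_{AA}e .$$
Flatness gives $\|\sigma W_{AA}e+rte\|\le r\delta$. Also $\|f-e\|\le L^{-4}$ and $rt\le C\sqrt L$. Thus Eq. (8) holds with $Y=\sigma X_{VV}$, provided $\|\sigma X_{AA}\|\le3r$.

The fields $h_i$, $i\notin A$, remain independent standard Gaussians, and $\mathbb E(h_i-\tau_+)_+^2\le e^{-\tau_+^2/2}=\phi L^{-15}$. The law of large numbers gives the first requirement. The bound on $Y_{BB}$ follows from Eq. (3) for $X$.

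Fix $B$ and put $n=|V|$. Then $Y=r_VZ$ with $r_V=r(1+O(L^{-8}))$. The matrix $Z$ is a $\sqrt{2/n}$-Lipschitz image of a standard Gaussian vector. Its norm is at most $2\sqrt2+o(1)$ w.h.p., and the lower edge of its symmetric part tends to $-\sqrt{2(1+\gamma)}$. By Gaussian concentration, the other bounds in (Y1) fail with probability at most $e^{-cn}$.

For (Y2), write $G=r_V^{-1}(Z-\zeta)^{-1}$ with $\zeta=-(1+z)/r_V$. These points $\zeta$ lie in a fixed compact set at distance at least $\varepsilon/2$ from $\mathcal E$. The least singular value of $Z-\zeta$, minimized over this set, is 1-Lipschitz in $Z$. It therefore exceeds $c_0/2$ except with probability $e^{-cn}$.

On that event, $u^{\mathsf T}(Z-\zeta)^{-1}v$ is Lipschitz in $Z$ and $\zeta$, by the resolvent identity. Extend its real and imaginary parts to Lipschitz functions of all $Z$, and apply concentration again. It lies within $\eta/C$ of $\mathfrak m(\zeta)u\cdot v$ except with probability $e^{-c'n}$, where $c'$ depends on $\eta$ but not on $\sigma$.

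We take a union bound over a finite net of $\zeta$, over $9^{2(m+1)}$ pairs $(u,v)$ in nets of the range of $P$, and over all $B$. The number of cases is at most $\exp(CkL^{-7})$, which is negligible against $e^{c'n}$. Finally, $g=\mathfrak m(\zeta)/r_V$ satisfies $|1/g-1-z|\le\gamma r_V\le\frac12$. ∎

### 4.2. From the average to the typical number

**Lemma 5.** W.h.p. there is a matrix $W'$ with $\|W-W'\|\le C\phi$ for which at least $\exp\{k(b-C\log L)\}$ sets are flat and regular.

*Proof.* Let $\mathcal F_A$ be the event that $A$ is flat, and $\pi=\mathbb P(\mathcal F_A)$. The covariance of $h_A$ is $K=I+\gamma ee^{\mathsf T}$. Shifting a symmetric ball by $t\mathbf 1$ multiplies its Gaussian measure by at least $\exp(-\frac12t^2\mathbf 1^{\mathsf T}K^{-1}\mathbf 1)$. Hence
$$\pi\ge e^{-kJ}\,\mathbb P(\|h_A\|\le\delta\sqrt k)\ge e^{-kJ}(\delta/2)^k. \tag{9}$$

Take two sets with $|A\cap A'|=j=\rho k$, and use primes for the quantities attached to $A'$. The cross-covariance $\Gamma$ of $h_A$ and $h'_{A'}$ has entries $\rho\delta_{il}+\gamma/k$ for $i,l\in A\cap A'$, and vanishes elsewhere. It has rank at most $j$ and norm at most $2\rho$. For a uniformly chosen pair of sets, this overlap has probability at most $\binom kj\phi^j$. We bound
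$$\Theta_j=\binom kj\phi^j\,\frac{\mathbb P(\mathcal F_A\cap\mathcal F_{A'})}{\pi^2}.$$

*Small overlaps, $\rho\le1/100$.* For two standard Gaussians of correlation $\varrho$, the ratio of the joint density at $(x,x')$ to the product density is at most $(1-\varrho^2)^{-1/2}e^{\varrho xx'}$. Apply this to each singular direction of $K^{-1/2}\Gamma K'^{-1/2}$. The density ratio of $(h_A,h'_{A'})$ is then at most
$$(1-4\rho^2)^{-j/2}\exp\big\{(K^{-1}h_A)^{\mathsf T}\Gamma K'^{-1}h'_{A'}\big\}.$$
On $\mathcal F_A$, the restriction of $K^{-1}h_A$ to $A\cap A'$ has norm at most $t\sqrt j+\delta\sqrt k$, and likewise for $A'$. Since $t^2\le4L$, the ratio is at most $e^{j(1+16\rho L)}$ on $\mathcal F_A\cap\mathcal F_{A'}$. Thus $\Theta_0\le1$ and
$$\Theta_j\le\big(e^{2+16\rho L}k\phi/j\big)^j .$$
For $\rho\le1/L$, this is at most $(Ck\phi/j)^j\le e^{Ck\phi}$. For $1/L<\rho\le1/100$, it is at most $(e^2L\phi^{0.84})^j\le1$.

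*Large overlaps, $\rho>1/100$.* The variables $e\cdot h$ and $e'\cdot h'$ have variance $1+\gamma$ and correlation $\rho^2$. On $\mathcal F_A\cap\mathcal F_{A'}$, both are at least $(t-\delta)\sqrt k$. The Gaussian tail of their sum gives
$$\mathbb P(\mathcal F_A\cap\mathcal F_{A'})\le\exp\{-2kJ/(1+\rho^2)+k\}.$$
By Eq. (9) and $2\rho^2/(1+\rho^2)\le\rho$,
$$\Theta_j\le\exp\{-\rho k(L-J)+Ck\log L\}\le1,$$
provided $C_0$ is large enough.

Let $\mathcal Z$ count the flat regular sets. By Lemma 4 and Eq. (9),
$$\mathbb E\mathcal Z\ge\tfrac12\tbinom Sk\pi\ge e^{k(b-C\log L)}.$$
Dropping regularity in the second moment gives
$$\mathbb E\mathcal Z^2\le4(k+1)e^{Ck\phi}(\mathbb E\mathcal Z)^2 .$$
The Paley-Zygmund inequality yields $\mathbb P(\mathcal Z\ge\frac12\mathbb E\mathcal Z)\ge e^{-C\phi^2S}$.

By Gaussian concentration, the standard Gaussian vector generating $W$ lies w.h.p. within distance $C\phi\sqrt S$ of this event. The map from that vector to $W$ is $\sqrt{2/S}$-Lipschitz, which proves the lemma. ∎

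Call the sets supplied by Lemma 5 *good*. The perturbation is harmless because $\sigma\|W-W'\|\le C/\sigma\ll\delta$. For a good set, $\sigma W'\mathbf 1_A=-rh$, with $h$ computed from $W'$. Using $ry=1$, we find for the true matrix $M$ that
$$M\mathbf 1_A-(1+\kappa)\mathbf 1=s+\xi,\qquad\|\xi\|\le3\delta\sqrt k, \tag{10}$$
where $s_i=0$ on $A$ and $s_i=rL^{-1/2}+r(\tau_+-h_i)_+\ge1/L$ off $A$. Moreover, for $|B|\le m$,
$$M_{VV}=I+Y+\kappa ff^{\mathsf T}+af^{\mathsf T}+fa'^{\mathsf T}+\Xi',\qquad\|\Xi'\|\le2/L. \tag{11}$$
The rest of Section 4 is deterministic, given Eqs. (3), (10), (11) and the properties of $Y$.

### 4.3. Stability in the presence of exceptional species

Eq. (10) says that $\mathbf 1_A/(1+\kappa)$ is almost an equilibrium. Correcting it will remove some species, add others, and create some very small abundances. The next lemma shows that a small set $B$ of such exceptions cannot destroy stability.

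**Lemma 6.** Let $A$ be good, $|B|\le m$ and $\operatorname{Re}z\ge0$. Suppose that $w,p\in\mathbb C^V$ satisfy:

i) $p_i=zd_iw_i$ for $i\in V\setminus B$, with $d_i$ real and $|d_i-1|\le2/L$;

ii) $\operatorname{Re}(\bar w_ip_i)\ge0$ and $\operatorname{Im}z\cdot\operatorname{Im}(\bar w_ip_i)\ge0$ for $i\in B$.

Then $\|M_{VV}w+p\|\ge\eta\|w\|$.

*Proof.* Suppose that $\|w\|=1$ and $\|M_{VV}w+p\|<\eta$. Put $\beta=f^{\mathsf T}w$. Multiply by $w^*$ and take real parts. By Eq. (11),
$$1+\operatorname{Re}w^*Yw+\kappa|\beta|^2+\operatorname{Re}w^*p\le\eta+Cr|\beta|+2/L. \tag{12}$$
Every term of $\operatorname{Re}w^*p$ is nonnegative, and $\|Y\|\le3r$. So Eq. (12) is impossible when $r\le r_0$, for a small absolute constant $r_0$.

Let $r>r_0$. Write $\approx$ for equality up to an error $C(\eta+o(1))$, where $C$ is independent of $\eta$ and $o(1)\to0$ as $\sigma\to\infty$. Eqs. (7) and (12) give $|\beta|\le CL^{-1/2}$ and $\operatorname{Re}w^*p\le C$.

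Taking imaginary parts instead gives $|\operatorname{Im}w^*p|\le C$. If $\operatorname{Im}z\neq0$, all terms of this sum have the same sign. Hence $|z|\,\|w_{V\setminus B}\|^2\le C$.

On the other hand, $|w^*Yw|\le1/L+C\|w_{V\setminus B}\|$, so Eq. (12) forces $\|w_{V\setminus B}\|\ge c$. Therefore $|z|\le z_0$ for an absolute constant $z_0$, and (Y2) applies.

Define
$$\psi=(zw-p)_B+\chi f,\qquad \chi=-\kappa\beta-a'^{\mathsf T}w .$$
Eq. (11) and i) give $(1+z+Y)w\approx\psi$, so $\|\psi\|\le C$. Since $\psi_i=\chi/\sqrt k$ on $V\setminus B$, also $|\chi|\le C$.

The vector $\psi$ lies in the range of $P$. By (Y2),
$$w\approx G\psi,\qquad Pw\approx g\psi,\qquad c\le|g|\le2 .$$
In particular $\|\psi\|\ge c$. Since $\beta\approx0$ and $|B|/k\approx0$, we have $Pw\approx w_B$. Thus $\psi\approx w_B/g$ and $\|w_B\|\ge c$.

Computing $w^*\psi$ in two ways gives
$$z\|w_B\|^2-w_B^*p_B+\chi\bar\beta\approx\|w_B\|^2/g,$$
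that is,
$$w_B^*p_B\approx-(1/g-z)\|w_B\|^2 .$$
The real part of the right side is at most $-\frac12\|w_B\|^2\le-c$. For small $\eta$ and large $\sigma$, this contradicts ii). ∎

### 4.4. Exact equilibria

**Lemma 7.** For each good $A$ there is a stable uninvadable equilibrium $x=v/(1+\kappa)$ with $\|v-\mathbf 1_A\|\le C\delta\sqrt k$ and at most $k+m$ species.

*Proof.* We use a degree argument, as is customary for complementarity problems [15]. Put $\Delta=v-\mathbf 1_A$. For $0\le\omega\le1$, let
$$R=Mv-(1+\kappa)\mathbf 1-\omega\xi=s+(1-\omega)\xi+M\Delta,\qquad\Psi_\omega(v)=\min(v,R),$$
with the minimum taken coordinatewise. Zeros of $\Psi_0$ are rescaled uninvadable equilibria. We work in the domain
$$\|\Delta\|_*:=\|\Delta\|/\sqrt k+\|\Delta\|_1/k\le L^{-6}.$$

Let $v$ be a zero of $\Psi_\omega$ in this domain. Write
$$R=s+\Delta+\vartheta\mathbf 1+F,\qquad \vartheta=\tfrac\mu S\mathbf 1\cdot\Delta,\qquad F=(1-\omega)\xi+(\sigma W+E)\Delta .$$
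Split $\Delta$ into blocks of $k$ coordinates in decreasing order of modulus, as in [16]. The norms of the blocks sum to at most $\sqrt k\|\Delta\|_*$. Eq. (3) then gives
$$\|F_I\|\le C\sqrt k\,L^{-11/2}\qquad\text{for }|I|\le k. \tag{13}$$

The set $B_1=\{i\in A:|\Delta_i|>1/L\}$ has at most $kL^{-10}$ elements. On $A\setminus B_1$ we have $R_i=s_i=0$, so Eq. (13) gives $|\vartheta|\le CL^{-11/2}$.

On $B_2=\{i\notin A:v_i>0\}$ we have $R_i=0$, hence $F_i\le-1/(2L)$. Applying Eq. (13) to subsets of $B_2$ gives $|B_2|\le CkL^{-9}$. Thus $B=B_1\cup B_2$ has at most $m$ elements, and $\Delta$ is supported on $V=A\cup B$.

Apply Lemma 6 with $z=0$, $w=\Delta_V$ and $p=(s-R)_V$. Its hypotheses hold for the following reasons:

- $p$ vanishes on $V\setminus B$.
- On $B_2$, we have $p_i\Delta_i=s_iv_i\ge0$.
- On $B_1$, either $p_i=0$, or $v_i=0$ and $p_i\Delta_i=R_i\ge0$.

Since $M_{VV}w+p=-(1-\omega)\xi_V$, we obtain
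$$\|\Delta\|\le C(1-\omega)\delta\sqrt k,\qquad \|\Delta\|_*\le C\delta<L^{-6}.$$
Hence no zero lies on the boundary of the domain, and the only zero at $\omega=1$ is $\mathbf 1_A$.

Near that point, $\Psi_1(v)=(R_A,v_{A^c})$. This affine map has determinant $\det M_{AA}$, which is nonzero by Lemma 6. The Brouwer degree is therefore $\pm1$, and $\Psi_0$ has a zero $v$ in the domain.

It remains to prove stability. The support $U$ of $v$ satisfies $A\setminus B\subset U\subset V$. Suppose that $\mathrm{diag}(v_U)M_{UU}w=-zw$ with $\operatorname{Re}z\ge0$. Extend $w$ by zero to $V$. Set $p_i=zw_i/v_i$ on $U$ and $p_i=-(Mw)_i$ on $V\setminus U$.

The hypotheses of Lemma 6 hold and $M_{VV}w+p=0$, so $w=0$. The same argument with every $v_i$ replaced by 1 treats $M_{UU}$. ∎

*End of the proof of Theorem 1(a).* For a given $A$, at most $(eSL/k)^{k/L}\le e^{2k}$ sets $A'$ satisfy $|A\triangle A'|<k/L$. We can therefore select $\exp\{k(b-C\log L)\}$ good sets whose symmetric differences all have size at least $k/L$.

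Since $\sqrt{k/L}\gg\delta\sqrt k$, Lemma 7 assigns distinct equilibria to them. Each has at most $k+m$ species, which is below the original value of $\phi S$. ∎

*Proof of Corollary 2.* Throughout, $L=(2+o(1))\log\sigma$.

For i), choose $y=(1+\gamma)(1+\varepsilon/2)$. Eq. (2) gives $b\ge(\varepsilon-o(1))\sqrt{\log\sigma}\gg\log L$, so Theorem 1(a) applies.

For ii), $b=(1+o(1))\gamma L/(1+\gamma)$ whenever $y$ is bounded. Use (b) at $\phi_M$ and (a) at $(1-\varepsilon)^2\phi_M$, and let $\varepsilon\to0$.

For iv), let $y_*=(\sqrt{1+\gamma}-1)\tau$. Then $b/L$ stays positive and bounded away from zero at $y=(1-\varepsilon)y_*$. It stays negative and bounded away from zero at $y=(1+\varepsilon)y_*$. Apply (a) and (b) respectively.

For iii), it suffices to exclude stable supports of size at least $n=\lceil(1+\varepsilon)\phi_MS\rceil$ and apply (b). Such a support contains a set $U'$ of size $n$ with $M_{U'U'}\succ0$. By interlacing, $\sigma W_{U'U'}$ then has at most one eigenvalue below $-1-\|E\|$.

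However, the limiting semicircle of this matrix has lower edge $-\sqrt{1+\varepsilon}$. The empirical spectral measure of the GOE obeys a large deviation principle at speed $n^2$, with the semicircle as unique minimizer [17]. So this event has probability at most $e^{-c(\sigma,\varepsilon)S^2}$, and a union bound over $2^S$ sets concludes. ∎

## 5. Demographic noise and long-lived states

We now prove Theorem 3. Fix a good set $A$, and put $v=(1+\kappa)N$, $\Delta=v-\mathbf 1_A$ and $R=s+\xi+M\Delta$. The generator of Eq. (1) is $\mathcal L/(1+\kappa)$, where
$$\mathcal L=\sum_i\big[(\lambda'-v_iR_i)\partial_i+T'v_i\partial_i^2\big],\qquad(\lambda',T')=(1+\kappa)^2(\lambda,T).$$
Eq. (7) and $r\tau>2.4$ give $\mu\phi/5\le1+\kappa\le2\mu\phi$. Hence $\sigma^{-q-7}\le\lambda'\le4\phi^2$.

We use Volterra's function [18], centred on the approximate equilibrium:
$$\Phi(v)=\sum_{i\in A}(v_i-1-\log v_i)+\ell,\qquad \ell=\sum_{i\notin A}v_i .$$
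Set $\nu=kL^{-11}$. The trap and its core are $\Omega=\{\Phi<\nu\}$ and $\Omega'=\{\Phi<\nu/2\}$.

*A restoring force.* Let $v\in\Omega$, and let $B$ index its $m$ largest coordinates outside $A$. Write $\Delta=w+u$, where $w$ is the restriction to $V=A\cup B$.

By Eq. (11), (Y1) and the assumption $r\sqrt{2(1+\gamma)}\le1-\varepsilon$,
$$w^{\mathsf T}(I+\sigma W+E)w\ge\tfrac\varepsilon4\|w\|^2-(rt+Cr^2)(f\cdot w)^2 .$$
The mean interaction contributes $\mu\phi(f\cdot w+\|u\|_1/\sqrt k)^2$ to $\Delta^{\mathsf T}M\Delta$. By Eq. (7), $rt+Cr^2\le0.9\mu\phi$. Also
$$(f\cdot w)^2\le\tfrac{10}9\big(f\cdot w+\|u\|_1/\sqrt k\big)^2+10\ell^2/k .$$
So the mean interaction compensates the negative term, up to an error $C\sqrt L\,\ell^2/k$.

Split $u$ into decreasing blocks of size $m$. Their norms sum to at most $\ell/\sqrt m$. By Eq. (3), the terms of $\Delta^{\mathsf T}\sigma W\Delta$ that involve $u$ are bounded by $C\sqrt L(\|w\|\ell/\sqrt m+\ell^2/m)$. Altogether,
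$$\Delta^{\mathsf T}M\Delta\ge c\|\Delta\|^2-CL^9\ell^2/k\ge c\|\Delta\|^2-C\ell/L^2,$$
where we used $\ell\le\nu$. Since $s\cdot\Delta\ge\ell/L$ and $\|\xi\|^2\le9kL^{-14}$, it follows that
$$\Delta\cdot R\ge c\|\Delta\|^2+\frac\ell{2L}-CkL^{-14}. \tag{14}$$

*An exponential Lyapunov function.* We have $\partial_i\Phi=\Delta_i/v_i$. Moreover, $\Delta_i^2/v_i\le v_i+1/v_i$ on $A$, and $\Delta_i^2/v_i=v_i$ off $A$. Therefore
$$e^{-\Phi}\mathcal Le^\Phi\le-\Delta\cdot R+\lambda'S+T'\sum_iv_i-(\lambda'-2T')\sum_{i\in A}\frac1{v_i}.$$
In $\Omega$ we have $\sum_iv_i\le2\Phi+2k\le S$. Also $\lambda'S\le4\phi k\ll kL^{-14}$ and $\lambda'-2T'\ge\lambda'/3$.

For every $v>0$,
$$v-1-\log v\le CL(v-1)^2+\lambda'/v .$$
The first term suffices when $v\ge\lambda'^2$, because $\log(1/\lambda')\le CL$. Otherwise, $\log(1/v)\le v^{-1/2}\le\lambda'/v$. Combining these bounds with Eq. (14) gives
$$e^{-\Phi}\mathcal Le^\Phi\le-c\,\Phi/L+CkL^{-14}\qquad\text{in }\Omega .$$
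The right side is negative when $\Phi\ge\nu/2$. Hence $\mathcal Le^\Phi\le ke^{\nu/2}$ throughout $\Omega$.

Apply Dynkin's formula up to the exit time, at which $\Phi=\nu$. A process started in $\Omega'$ leaves $\Omega$ before time $t_1$ with probability at most $(1+kt_1)e^{-\nu/2}$. For $t_1=e^{\nu/4}$ and large $S$, this is at most $e^{-\nu/8}$. The level $\nu$ is proportional to $S$, as required.

Finally, for $v\in\Omega$ the set $\{i:v_i\ge\frac12\}$ differs from $A$ in at most $6\nu<k/(2L)$ places. The traps of the separated good sets selected in Section 4.4 are therefore disjoint. ∎

## 6. Conclusions and perspectives

The mechanism behind these results can be read from Eq. (2). Choosing a community yields an entropy $L$ per member. Resisting invasions requires each member to receive a field of about $\tau=\sqrt{2L}$. For independent interactions, this costs the whole entropy to leading order. With reciprocity, the species that help a member also tend to be helped by it, and the cost is divided by $1+\gamma$. Any positive correlation therefore leaves exponentially many communities once $\sigma$ is large enough.

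This establishes, at large $\sigma$, the exponential multiplicity reported in [1,5], determines its rate, and extends it to every $\gamma>0$. It also shows that $\gamma_{FR}(\sigma)\to0$. This contradicts the extrapolation in [8], but not the saddle-point equations from which it was made.

Several questions remain open. Our thresholds on $\sigma$ are large and not explicit, and the argument does not reach the transition at $\sqrt2/(1+\gamma)$. The bound on $\gamma_{FR}$ is one-sided. For $\gamma<1$, we have not excluded stable equilibria above May's bound, so Corollary 2 ii) is only a lower bound on their total number.

We have also not addressed the one-step or Gardner structure of the Gibbs measure, or the size of the basins of attraction. The stable communities found here may coexist with chaotic motion from generic initial conditions. It would be interesting to know which assembly histories lead to them.
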